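# Alternating covers of curves and the alternating analogue of Shafarevich's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every geometrically integral curve over an infinite field has a rational function, defined over that field, whose arithmetic and geometric monodromy groups are both $A_n$ for some $n\ge5$. In characteristic zero we determine exactly which large $n$ occur. It follows that the compositum $\mathbb Q^{\rm alt}$ of all alternating extensions of $\mathbb Q$ is pseudo algebraically closed, which answers a 1992 question of Fried and Völklein. We also prove Fried's alternating analogue of Shafarevich's conjecture, for every number field and every infinite set of degrees.

## 1. Introduction

For a field $K$ and a set $I$ of positive integers, let $K^{{\rm alt},I}$ be the compositum of all Galois extensions of $K$ with group $A_n$, $n\in I$. Write $K^{\rm alt}$ when $I=\{5,6,\dots\}$. Let $G_K$ be the absolute Galois group of $K$, and $\hat F_\omega$ the free profinite group of countably infinite rank.

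A field is *pseudo algebraically closed* (PAC) if every geometrically integral variety over it has a rational point. It is *ample* if every smooth curve with a rational point has infinitely many. An *$(A_n,A_n)$-cover* of a curve $X/K$ is a separable function $f\in K(X)$ of degree $n$ whose arithmetic and geometric monodromy groups both equal $A_n$.

### Previous results

* **Symmetric groups.** Every curve has an $(S_n,S_n)$-cover. This is due to Fried and Jarden in characteristic zero and to Neumann [N] in general; see [FJ, Ch. 18]. Fried and Völklein [FV] used it to obtain an exact sequence $1\to\hat F_\omega\to G_{\mathbb Q}\to\prod_{n\ge2} S_n\to1$. They asked whether $\mathbb Q^{\rm alt}$ is PAC [FV, p. 476].
* **Alternating groups over $\mathbb C$.** A general curve of genus $g\ge3$ has an $A_n$-cover for $n\ge 2g+1$ (Magaard–Völklein [MV]). Every curve has one for $n\geq 12g+4$ (Artebani–Pirola [AP]). These results do not control the field of definition.
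* **Alternating groups over $\mathbb Q$.** Hilbert treated $X=\mathbb P^1$, and Mestre [M] lifted such covers to the nonsplit double cover $\mathrm{Spin}_n$ of $A_n$. Fried [F, §5.2] asks whether every curve over $\mathbb Q$ has an $(A_n,A_n)$-cover, and whether $G_{\mathbb Q^{{\rm alt},I}}$ is free. He shows that covers with odd ramification cannot settle the first question, because some curves have no such cover over $\mathbb Q$.

To my knowledge these questions have remained open. I have not been able to search the literature, and references other than [F] are from memory.

### New results

**Theorem A.** *Let $K$ be a Hilbertian field of any characteristic, and let $I$ contain all large integers. Then $K^{{\rm alt},I}$ is PAC and Hilbertian. If $K$ is countable, then $G_{K^{{\rm alt},I}}\cong\hat F_\omega$.*

**Theorem B.** *Let $K$ be a number field and $I$ any infinite set of positive integers. Then $K^{{\rm alt},I}$ is ample and Hilbertian, and $G_{K^{{\rm alt},I}}\cong\hat F_\omega$. For $I\subseteq\{5,6,\dots\}$, restriction to this field gives an exact sequence*
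$$1\longrightarrow \hat F_\omega\longrightarrow G_K\longrightarrow\prod_{n\in I}A_n^{\mathbb N}\longrightarrow 1 .$$
*If every positive integer divides a member of $I$, then $K^{{\rm alt},I}$ is PAC.*

The geometric input is the following.

**Theorem C.** *Let $K$ be an infinite field and $F/K$ a finitely generated regular extension of transcendence degree $d\ge1$. For infinitely many $n$ there is a transcendence basis $t_1,\dots,t_d$ such that $F/K(t_1,\dots,t_d)$ is separable of degree $n$, and its Galois closure is regular over $K$ with group $A_n$.*

For curves in characteristic zero we prove a sharp version. For a nondegenerate quadratic form $q=\langle a_1,\dots,a_n\rangle$ over $K$, put
$$w(q)=\prod_i\bigl(1+(a_i)\bigr)=1+w_1(q)+w_2(q),$$
computed in $H^*(K,\mathbb Z/2)$ with terms of degree at least $3$ discarded. The expressions $1+\alpha_1+\alpha_2$ form an abelian group $\Lambda$ killed by $4$.

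For a closed point $P$ of $X$, let $q_P$ be the trace form $a\mapsto\mathrm{Tr}_{K(P)/K}(a^2)$. For a divisor $Z=\sum m_PP$, put $w(Z)=\prod w(q_P)^{m_P}$. Thus $w_1(Z)$ is the discriminant of $Z$. Define

* $\delta_1(X)$ as the least positive degree of a divisor with $w_1=0$;
* $\delta_2(X)$ as the least positive degree of a divisor with $w=1$.

If $X$ has a divisor of degree $e$, then $\delta_1\mid 2e$ and $\delta_2\mid 4e$. If $X(K)\neq\emptyset$, then $\delta_1=\delta_2=1$.

**Theorem D.** *Let $X$ be a smooth projective geometrically connected curve over a field $K$ of characteristic zero. For all sufficiently large $n$:*

1. *$X$ has an $(A_n,A_n)$-cover over $K$ if and only if $\delta_1(X)\mid n$.*
2. *$X$ has such a cover $f$ whose Galois closure embeds in a $K$-regular $\mathrm{Spin}_n$-extension of $K(f)$ if and only if $\delta_2(X)\mid n$.*

*The covers can be chosen so that every branch cycle, except the one over $\infty$, is a 3-cycle. Their poles can be required to include any finite set fixed in advance.*

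Fried's examples show that the exceptional fibre over $\infty$ cannot be dispensed with. Nor can $\delta_1$ be replaced by the index. On the conic $x^2+y^2+z^2=0$ over $\mathbb Q$, a divisor of degree $2k$ has discriminant of sign $(-1)^k$, so the index is $2$ but $\delta_1=4$.

**Corollary E.** *Let $A\ne0$ be an abelian variety over a number field $K$. For every large $n$ there are infinitely many $A_n$-extensions $L/K$ such that $A(L)\otimes\mathbb Q$ contains the standard representation of dimension $n-1$.*

For elliptic curves, Im and König [IK] obtained rank growth over $A_n$-extensions assuming the parity conjecture.

### The method

As in [AP], we make a differential $s^2\omega$ exact by solving a fixed number of quadratic equations in $s$. There, $\omega$ comes from a theta characteristic and the equations are solved over $\mathbb C$.

We instead take $\omega=dx$ for an arbitrary function $x$, and place all zeros of $dx$ among the poles of $f=\int s^2dx$. This avoids Fried's obstruction. It also makes all the quadrics vanish on $K[x]$, so that they can be solved over $K$ by linear algebra. A trace form computation then controls the arithmetic monodromy.

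## 2. Functions with triple critical points

In §§2–3, $K$ has characteristic zero and $X$ is as in Theorem D. A bar denotes extension of scalars to $\bar K$.

Call a nonconstant $f\in K(X)$ a *3-cycle function* if over each finite geometric branch point there is exactly one ramified point, and its index is $3$. Since $\mathbb A^1_{\bar K}$ is simply connected, the geometric monodromy group of such an $f$ is generated by 3-cycles. It is transitive, so it equals $A_{\deg f}$ [F, §2.2].

Let $x\in K(X)$ be nonconstant. An effective divisor $\sum_{P\in S}n_PP$ with support $S$ is *$x$-admissible* if $S$ contains all zeros and poles of $dx$, and
$$n_P\equiv1+\operatorname{ord}_P(dx)\pmod 2\qquad(P\in S).$$

**Proposition 2.1.** *Fix $x$ and a finite set $S$ of closed points containing the zeros and poles of $dx$. Every $x$-admissible divisor with support $S$ and with all multiplicities sufficiently large is the polar divisor of a 3-cycle function in $K(X)$.*

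The set $S$ contains the poles of $x$. So $U=X\setminus S$ is affine, and $x\in R:=\mathcal O(U)$. The derivation $\partial=d/dx$ preserves $R$, and $x-x(a)$ is a local parameter at each $a\in U(\bar K)$.

The space $R/\partial R\cong H^1_{\rm dR}(U)$ has finite dimension $h$. Choose a basis $\lambda_1,\dots,\lambda_h$ of the linear forms on $R$ that vanish on $\partial R$. Choose also a $K$-linear map $J:R\to R$ with $\partial J\partial=\partial$. Extend these maps to $\bar R$.

Let $\Omega$ be the variety of pairs of distinct points of $\bar U$. For $(a,b)\in\Omega$ put
$$\lambda_{a,b}(r)=(Jr)(a)-(Jr)(b).$$
Since $J\partial g-g$ is constant, $\lambda_{a,b}(\partial g)=g(a)-g(b)$.

**Lemma 2.2.** *Let $\lambda=c_0\lambda_{a,b}+\sum_{i=1}^h c_i\lambda_i$, with the $c_i\in\bar K$ not all zero. Then the bilinear form $(u,v)\mapsto\lambda(uv)$ on $\bar R$ is nondegenerate.*

*Proof.* Suppose $u\neq0$ and $\lambda(u\bar R)=0$. Take any $r\in\bar R$ and $e\in\bar K$. There is $g\in\bar R$ with
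$$\partial g\equiv r \pmod{u\bar R},\qquad g(a)-g(b)=e.$$
Indeed, the congruence prescribes finitely many Taylor coefficients of $g$ at the zeros of $u$, none of them a constant term. So the Chinese remainder theorem applies.

Now $\lambda(r)=\lambda(\partial g)=c_0e$. As $e$ and $r$ are arbitrary, $c_0=0$ and $\lambda=0$. Hence all $c_i$ vanish, a contradiction. ∎

Let $T\subset R$ be the span of $1,x,\dots,x^{h-1}$. For $y\in \bar R$ put
$$\Delta(y)=\det\bigl(\lambda_i(x^{j-1}y)\bigr)_{1\le i,j\le h}.$$
If $h=0$, then $T=0$ and $\Delta=1$.

**Lemma 2.3.** *There is a finite-dimensional subspace $V\subset R$ such that:*

(a) *every form in Lemma 2.2 has rank at least $2h+6$ on $\bar V$;*

(b) *$\Delta$ is not identically zero on $\bar V$.*

*Proof.* Exhaust $R$ by finite-dimensional subspaces $V_1\subset V_2\subset\cdots$. We show that each property holds for $V_j$ with $j$ large.

(a) The parameters $((a,b),[c])\in\Omega\times\mathbb P^h$ for which the rank on $\bar V_j$ is less than $2h+6$ form a closed set. These sets decrease with $j$. Their intersection is empty by Lemma 2.2, since $\bar R$ is infinite-dimensional. By noetherianity, one of them is empty.

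(b) Assume $h>0$. For each nonzero $\lambda=\sum_{i=1}^h c_i\lambda_i$, Lemma 2.2 shows that the map
$$\bar R\to\bar T^*,\qquad y\mapsto(u\mapsto\lambda(uy)),$$
is onto. By the same noetherian argument on $\mathbb P^{h-1}$, for large $j$ all these maps are onto when restricted to $\bar V_j$. Their kernels then have codimension $h$ and vary in a family of dimension $h-1$. So the union of the kernels is not all of $\bar V_j$. That union is the zero set of $\Delta$. ∎

**Lemma 2.4.** *Let $Q_1,\dots,Q_k$ be quadratic forms on $\bar K^d$ whose nontrivial linear combinations all have rank at least $2k$. Their common zero set has dimension at most $d-k$.*

*Proof.* The differentials $dQ_i$ are dependent exactly on the union of the radicals of the nontrivial combinations. This union has dimension at most $(d-2k)+(k-1)$. Away from it, the zero set is smooth of codimension $k$. ∎

*Proof of Proposition 2.1.* Let $\sum n_PP$ be the given divisor. Put
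$$m_P=\tfrac12\bigl(n_P+1+\operatorname{ord}_P(dx)\bigr),\qquad D=\sum_{P\in S}m_PP.$$
Let $\mathcal L=H^0(X,\mathcal O(D))\subset R$ and $d=\dim\mathcal L$. If all $n_P$ are large, then $D$ is very ample, and every element of $V+T$ has pole order less than $m_P$ at each $P\in S$. Consider the $K$-variety
$$Y=\{s\in\mathcal L:\ \Delta(s)\ne0,\ \ \lambda_1(s^2)=\dots=\lambda_h(s^2)=0\}.$$

Since $K[x]\subset\partial R$, for $u\in T$ we have
$$\Delta(y+u)=\Delta(y),\qquad \lambda_i\bigl((y+u)^2\bigr)=\lambda_i(y^2)+2\lambda_i(uy).$$
Write $\mathcal L=\mathcal L_1\oplus T$. For $y\in\mathcal L_1$ with $\Delta(y)\neq0$, Cramer's rule gives a unique $u\in T$ with $y+u\in Y$, and $u$ is a regular function of $y$. So $Y$ is $K$-isomorphic to the open set $\{\Delta\ne0\}$ of $\mathcal L_1$, which is nonempty by Lemma 2.3(b). In particular, $\bar Y$ is irreducible of dimension $d-h$, and $Y(K)$ is dense in it.

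We claim that each of the following conditions confines $s$ to a proper closed subset of $\bar Y$.

*(i) The pole order of $s$ at some $P\in S$ is less than $m_P$.* This defines a proper subspace of $\mathcal L$ containing $T$, hence a proper subspace of $\mathcal L_1$.

*(ii) $s$ has a multiple zero $a\in\bar U$.* For fixed $a$, this defines a subspace of codimension $2$ in $\bar{\mathcal L}$. Restricting a quadratic form to that subspace lowers its rank by at most $4$. By Lemmas 2.3(a) and 2.4, the $h$ equations $\lambda_i(s^2)=0$ cut out in it a set of dimension at most $d-2-h$. Letting $a$ vary gives dimension at most $d-h-1$.

*(iii) $s(a)=s(b)=0$ and $\lambda_{a,b}(s^2)=0$ for some $(a,b)\in\Omega$.* For fixed $(a,b)$ we again have a subspace of codimension $2$, now with $h+1$ quadratic equations. Their nontrivial combinations have rank at least $2h+2$ on it. So the solutions have dimension at most $d-h-3$. Letting $(a,b)$ vary gives dimension at most $d-h-1$.

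Choose $s\in Y(K)$ satisfying none of (i)–(iii), and put $f=J(s^2)\in R$. Since $s^2\in\partial R$, we have
$$df=s^2\,dx.$$
At $P\in S$ this differential has a pole of order exactly $n_P+1$. So $f$ has the required polar divisor. The critical points of $f$ in $\bar U$ are the zeros of $s$. They have ramification index $3$ because (ii) fails, and distinct images because (iii) fails. ∎

## 3. Arithmetic monodromy: proof of Theorem D

Here a *reduced divisor* is a sum of distinct closed points, possibly empty. For such a divisor $Z$, let $q_Z$ be the orthogonal sum of the $q_P$ with $P\in Z$.

We use two standard facts about Witt groups [L, Chs. VI and IX].

* (Springer.) $W(k((z)))=W(k)\oplus\langle z\rangle W(k)$. The two components are called the first and second residues.
* (Milnor.) A class in $W(K(t))$ whose second residues vanish at all finite places comes from $W(K)$.

The principle that odd ramification makes the trace form constant goes back to Mestre and Serre. We also need the value of the constant.

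**Lemma 3.1.** *Let $f$ be a 3-cycle function with polar divisor $\sum n_PP$. All unramified fibres $f^{-1}(t_0)$, $t_0\in K$, have the same trace form $q_f$ up to isometry. The trace form of $K(X)/K(f)$ is $q_f\otimes K(f)$, and*
$$q_f=\sum_P\langle n_P\rangle\,q_P\quad\text{in }W(K).\tag{3.1}$$

*Proof.* In characteristic zero, a finite extension of $k((z))$ has the form $k'((\pi))$ with $\pi^e=az$ and $a\in k'^*$. Compute its trace form over $k'((z))$ in the basis $1,\pi,\dots,\pi^{e-1}$. The result is the sum of $\langle e\rangle$, some hyperbolic planes, and, if $e$ is even, $\langle eaz\rangle$. Hence its trace form over $k((z))$ has first residue $\langle e\rangle$ times the trace form of $k'/k$. Its second residue is zero if $e$ is odd.

By Milnor's theorem, the Witt class of the trace form of $K(X)/K(f)$ therefore comes from a class in $W(K)$. That class equals the first residue at any rational place. At an unramified $t_0$ this residue is the trace form of the fibre. At $\infty$ it is the right side of (3.1). Finally, forms with the same rank and Witt class are isometric. ∎

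Write $w(f)=w(q_f)$. We need two elementary properties of $w$.

**(W1)** Forms with the same Witt class and with ranks congruent modulo $8$ have the same $w$. Indeed, they differ by a multiple of four hyperbolic planes, and $\Lambda$ is killed by $4$.

**(W2)** If $q$ has rank $m$ divisible by $4$ and $w(q)=1$, then $w(\langle\nu\rangle q)=1$ for all $\nu\in K^*$. This follows from
$$w_1(\langle\nu\rangle q)=w_1(q)+m(\nu),$$
$$w_2(\langle\nu\rangle q)=w_2(q)+(m-1)(\nu)w_1(q)+\tbinom m2(\nu)^2 .$$

**Proposition 3.2.** *Fix $\alpha\in\Lambda$ and a finite set $\Sigma$ of closed points. For all sufficiently large $n$, if some divisor of degree $n$ has $w=\alpha$, then there is a 3-cycle function $f$ of degree $n$ with $w(f)=\alpha$ whose poles include $\Sigma$.*

*Proof.* **Step 1: a group of movable classes.** Choose a 3-cycle function $f_1$ by Proposition 2.1, and put $m=4\deg f_1$. Call a sum of four distinct unramified rational fibres of $f_1$ a *block*. A block $B$ has degree $m$ and $w(B)=1$. There are blocks avoiding any given finite set.

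Write the torsion abelian group $\mathbb Z/2m\times\Lambda$ additively. In it, put
$$[Z]=(\deg Z,w(Z)),\qquad [f]=(\deg f,w(f)).$$
Let $\Gamma$ be the set of $\gamma$ such that, for every finite set of closed points, some reduced divisor $Z$ avoiding that set has $[Z]=\gamma$.

The set $\Gamma$ contains $0$ and is closed under addition. As the ambient group is torsion, $\Gamma$ is a subgroup. It contains $[B]$ for every block. By Lemma 3.1 it contains $[f]$ for every 3-cycle function $f$.

**Step 2: adding poles.** Let $f$ be a 3-cycle function whose polar divisor $E$ is $x$-admissible. Let $Z$ be reduced and let $B$ be zero or a block, with $E,Z,B$ pairwise disjoint. Let $\kappa\equiv1\pmod{2m}$ be a perfect square, and let $\nu$ be odd.

The divisor $\kappa(E+Z)+\nu B$ is $x$-admissible, and its support does not depend on $\kappa$ or $\nu$. So for all large $\kappa$ and $\nu$ it is the polar divisor of a 3-cycle function $f^*$, and
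$$\deg f^*=\kappa(\deg f+\deg Z)+\nu\deg B.\tag{3.2}$$
By (3.1), the forms $q_{f^*}$ and $q_f\perp q_Z\perp\langle\nu\rangle q_B$ have the same Witt class. By (3.2), their ranks agree modulo $2m$, hence modulo $8$. Now (W1) and (W2) give
$$[f^*]=[f]+[Z]+[B].\tag{3.3}$$

**Step 3: $\Gamma$ contains the class of every divisor.** Let $P$ be a closed point and $x$ a uniformizer at $P$. Then $dx$ has order zero at $P$. Proposition 2.1 gives a 3-cycle function $f$ whose polar divisor is $x$-admissible and avoids $P$. Step 2 with $Z=P$ and $B=0$ gives $[P]=[f^*]-[f]\in\Gamma$.

**Step 4: conclusion.** Fix a residue $\rho$ modulo $2m$ with $(\rho,\alpha)\in\Gamma$. Choose $x$ and a 3-cycle function $f$ whose polar divisor $E$ is $x$-admissible and contains $\Sigma$. Choose a block $B$ disjoint from $E$. By the definition of $\Gamma$, there is a reduced $Z$ disjoint from both with
$$[Z]=(\rho,\alpha)-[f]-[B].$$
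Apply Step 2 with one fixed large $\kappa$ and all large odd $\nu$. By (3.3), the resulting functions have $w=\alpha$. By (3.2), their degrees include all large integers congruent to $\rho$ modulo $2m$.

There are only finitely many residues $\rho$. By Step 3, the degree of any divisor with $w=\alpha$ lies in one of those just treated. ∎

*Proof of Theorem D.* We use the following facts about an étale algebra of rank $n\geq4$ over a field $k$ of characteristic zero. The associated homomorphism $G_k\to S_n$ lands in $A_n$ if and only if the trace form has $w_1=0$. In that case it lifts to $\mathrm{Spin}_n$ if and only if $w_2=0$ (Serre [S1]).

If a cover as in (1) exists, a general rational fibre is a divisor of degree $n$ with $w_1=0$. If a cover as in (2) exists, such a fibre has $w=1$. This proves necessity.

For sufficiency in (1), choose $Z_1$ of degree $\delta_1$ with $w_1(Z_1)=0$. The multiples of $Z_1$ give at most four values of $w$. Apply Proposition 3.2 to each value. For every large multiple $n$ of $\delta_1$, we get a 3-cycle function $f$ of degree $n$ with $w_1(f)=0$ and the prescribed poles. Its geometric monodromy group is $A_n$. Its arithmetic monodromy group lies in $A_n$ by Lemma 3.1.

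For (2), apply Proposition 3.2 with $\alpha=1$. Then $G_{K(f)}\to A_n$ lifts to $\mathrm{Spin}_n$. Since the double cover is nonsplit, no proper subgroup of $\mathrm{Spin}_n$ maps onto $A_n$. So the lift is already surjective on $G_{\bar K(f)}$, and it defines a regular $\mathrm{Spin}_n$-extension. ∎

## 4. Proof of Theorem C

By the Matsusaka–Zariski theorem [FJ, §10.5], there are algebraically independent $t_1,\dots,t_{d-1}\in F$ such that $F/K(t_1,\dots,t_{d-1})$ is regular. Regularity is transitive, so we may assume $d=1$.

Theorem D settles characteristic zero. Assume from now on that $K$ is infinite of characteristic $p>0$. We do not assume that $F$ has a smooth projective model.

For a finite separable extension $E'/E$, let $\operatorname{sgn}(E'/E)\in H^1(E,\mathbb Z/2)$ be the sign of the Galois action on the embeddings of $E'$. The formula for the determinant of an induced representation gives
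$$\operatorname{sgn}(E''/E)=\operatorname{cor}_{E'/E}\operatorname{sgn}(E''/E')+[E'':E']\operatorname{sgn}(E'/E).\tag{4.1}$$
Corestriction is the norm on square classes if $p\ne2$. It is the trace on Artin–Schreier classes if $p=2$.

**Step 1.** *There are a smooth affine model $U=\operatorname{Spec}R$ of $F$ and a finite étale map $x:U\to\mathbb A^1$ of even degree with $\operatorname{sgn}(F/K(x))=0$.*

Choose a separating element $x_0$ and an affine model $U$ on which $x_0:U\to\mathbb A^1$ is étale. Let $S$ be the finite set of places of $F/K$ outside $U$. We use the familiar device of adding a $p$-th power (Abhyankar, Katz, Kedlaya).

Take $g_0\in R$ with poles of large order at all places in $S$, and put $x_1=x_0+g_0^p$. Then $dx_1=dx_0$, and the set of poles of $x_1$ is $S$. So $x_1:U\to\mathbb A^1$ is finite étale.

Each polynomial $\psi_k(z)=z^{2pk}+z$ is a finite étale self-map of $\mathbb A^1$. Thus $x_2=\psi_1(x_1)$ is finite étale of even degree. Its sign character comes from an étale double cover of $\mathbb A^1_K$. It is therefore represented by a constant $c\in K^*$ if $p\ne2$, and by a polynomial $\beta(x_2)$ if $p=2$.

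Put $x=\psi_k(x_2)$ with $k$ large. If $p\neq2$, the norm of $c$ to $K(x)$ is the square $c^{2pk}$. If $p=2$, Euler's formula and $\psi_k'=1$ give $\mathrm{Tr}(x_2^i)=0$ for $0\le i\le 2pk-2$, so $\mathrm{Tr}\,\beta(x_2)=0$. In both cases (4.1) proves the claim.

**Step 2: the functions.** Fix an odd prime $\ell\ne p$ and a power $q>\ell$ of $p$. Fix generators $g_1,\dots,g_m$ of the $K$-algebra $R$ that include $x,x^2,x^3$. For a large power $r$ of $p$ and $c\in K^m$, put
$$y=x^r+x,\qquad g=\sum c_ig_i,\qquad f_0=y^\ell,\qquad f=y^\ell+g^q .$$
For $r$ large, independently of $c$, the functions $f$ and $f_0$ have the same polar divisor. So $f:U\to\mathbb A^1$ is finite of degree $n=\ell r\deg x$.

We have $df=\ell y^{\ell-1}dx$. So the critical points of $f$ in $\bar U$ are the zeros of $y$, and these zeros are simple. At such a zero $a$, the function
$$f-f(a)=y^\ell+(g-g(a))^q$$
vanishes to order exactly $\ell$. Hence every geometric inertia group over $\mathbb A^1$ is generated by a product of disjoint $\ell$-cycles, and lies in $A_n$.

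**Step 3.** *For large $r$ and every $c$, $\operatorname{sgn}(F/K(f))=0$.*

Fix $P\in S$, with completion $F_P$ and normalized valuation $v$. Put
$$\eta=y\bigl((1+g^q/y^\ell)^{1/\ell}-1\bigr)\in F_P .$$
Then $(y+\eta)^\ell=f$. Moreover
$$v(\eta)=qv(g)-(\ell-1)r\,v(x)$$
tends to $+\infty$ with $r$, uniformly in $c$. By Hensel's lemma there is $\epsilon\in F_P$ with $\epsilon^r+\epsilon=\eta$ and $v(\epsilon)=v(\eta)$. The element $\xi=x+\epsilon$ satisfies $(\xi^r+\xi)^\ell=f$.

Let $\sigma:K((1/x))\to F_P$ be the continuous $K$-embedding with $\sigma(x)=\xi$. It sends $f_0$ to $f$. For $a\in K[[1/x]]$ we have $v(\sigma a-a)\ge v(\epsilon)$.

Write $F_P=K((1/x))(\theta)$ with $\theta$ integral, and let $H$ be its minimal polynomial, which is separable. Once $v(\epsilon)>2v(H'(\theta))$, Hensel's lemma gives a root of $\sigma H$ in $F_P$. So $\sigma$ extends to an embedding $F_P\to F_P$. This embedding is onto, because
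$$[F_P:K((1/\xi))]=-v(\xi)\deg P=[F_P:K((1/x))].$$

Doing this for every $P\in S$ shows that the two $K((1/t))$-algebra structures on $\prod_{P\in S}F_P$, given by $t=f_0$ and by $t=f$, are isomorphic. By Step 1 and (4.1), $\operatorname{sgn}(F/K(f_0))=0$. Hence $\chi=\operatorname{sgn}(F/K(f))$ becomes trivial over $K((1/f))$.

Together with Step 2, this shows that $\chi$ is geometrically unramified on all of $\mathbb P^1$. So $\chi$ comes from a character of $G_K$. Being trivial over $K((1/f))$, it is trivial.

**Step 4.** *For fixed large $r$ and suitable $c\in K^m$, the geometric monodromy group contains $A_n$.*

For general $c$, the function $g$ separates the finitely many zeros of $y$. The critical values $g(a)^q$ are then distinct, so the group contains an $\ell$-cycle.

Let $\Omega$ be the irreducible surface of pairs of distinct points of $\bar U$. Since the $g_i$ separate points, there is a morphism $\Phi:\Omega\to\mathbb P^m$ given by
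$$\Phi(a,b)=\bigl(f_0(a)-f_0(b):(g_1(a)-g_1(b))^q:\dots:(g_m(a)-g_m(b))^q\bigr).$$
Among its coordinate ratios are
$$(x(a)+x(b))^q\quad\text{and}\quad(x(a)^2+x(a)x(b)+x(b)^2)^q.$$
These are algebraically independent, so the image of $\Phi$ has dimension $2$. By Bertini's irreducibility theorem, valid in every characteristic [J, §6], the preimage of a general hyperplane is irreducible.

The hyperplanes with coefficients $(1:c_1^q:\dots:c_m^q)$, $c\in K^m$, are Zariski dense because $K$ is infinite. The preimage of such a hyperplane is $\{(a,b)\in\Omega:f(a)=f(b)\}$. Its irreducibility implies that the geometric monodromy group is 2-transitive.

By Jordan's theorem, a primitive group of degree $n$ containing a cycle of prime length $\ell\le n-3$ contains $A_n$. This proves Step 4.

Steps 3 and 4 give an $(A_n,A_n)$-cover for every large $r$. This proves Theorem C. ∎

## 5. Absolute Galois groups

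We use the following published results.

**(F1)** An algebraic extension $M$ of an infinite field $K$ is PAC if every geometrically integral affine curve over $K$ has an $M$-point [FJ, Thm. 11.2.3].

**(F2)** A proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian (Weissauer; [FJ, §13.9]).

**(F3)** If $M$ is countable, ample and Hilbertian, and $G_M$ is projective, then $G_M\cong\hat F_\omega$. This is Pop's theorem [P] combined with Iwasawa's criterion. PAC fields are ample and have projective absolute Galois group [FJ, Ch. 11].

**(F4)** Let $M\subset\bar{\mathbb Q}$ be totally imaginary, with every nonarchimedean local degree divisible by every positive integer. Then $G_M$ has cohomological dimension at most $1$, so it is projective [S2, II.3.3].

**(F5)** (Hilbert specialization.) Let $f$ be an $(A_n,A_n)$-cover over a Hilbertian field $K$. For infinitely many $t\in K$, the fibre $f^{-1}(t)$ is a closed point of degree $n$ whose splitting field has group $A_n$. That field can be taken linearly disjoint from any given finite separable extension of $K$. If $K$ is a number field, these $t$ are dense in each completion of $K$.

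**Lemma 5.1.** *Let $M$ be the compositum of a family of distinct Galois extensions of $K$ with alternating groups. Let $L$ be a member with group $A_n$, $n\ge5$, and let $M'$ be the compositum of the other members. Then $L\cap M'=K$. If $K$ is Hilbertian, so is $M$.*

*Proof.* Let $L'$ be another member. Every alternating group is simple or solvable, so $L\cap L'=K$. Thus $G_{L'}$ maps onto $\mathrm{Gal}(L/K)$.

If two normal subgroups of $G_K$ map onto this perfect group, then so does their commutator, and hence so does their intersection. By induction, $L$ is linearly disjoint from every finite compositum of other members. So $L\cap M'=K$. Now apply (F2) to $M=M'L$. ∎

*Proof of Theorem A.* By Theorem C and (F5), every geometrically integral curve over $K$ has infinitely many points over $K^{{\rm alt},I}$. So this field is PAC by (F1). It is Hilbertian by Lemma 5.1, and (F3) gives the last assertion. ∎

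*Proof of Theorem B.* Put $M=K^{{\rm alt},I}$. By Hilbert's theorem, each $A_n$ with $n\ge5$ occurs infinitely often over $K$. Lemma 5.1 therefore shows that $M$ is Hilbertian, and gives the stated form of $\mathrm{Gal}(M/K)$.

If every positive integer divides a member of $I$, then $I$ contains arbitrarily large multiples of $\delta_1(X)$ for each curve $X$. In that case Theorem D, (F5) and (F1) show that $M$ is PAC.

Now let $I$ be any infinite set. By (F3), it remains to prove that $M$ is ample and that $G_M$ is projective.

*$M$ is ample.* Let $C$ be a smooth curve over $M$ with a rational point $c$. We may assume that $C$ is affine and connected, and that $(C,c)$ is defined over a finite extension $L/K$ inside $M$.

The Weil restriction $V=\mathrm{Res}_{L/K}C$ is smooth, and $c$ gives a point $v\in V(K)$. All but one of a system of local parameters at $v$ cut out, near $v$, a smooth connected $K$-curve $Y$ through $v$. It is geometrically integral because it has a rational point.

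The canonical map $\pi:V_L\to C$ induces a bijection from the $K$-rational tangent vectors at $v$ to the $L$-rational tangent vectors at $c$. Hence $\pi$ is nonconstant on $Y_L$.

The smooth completion of $Y$ has $\delta_1=1$. By Theorem D it has an $(A_n,A_n)$-cover for some $n\in I$. So $Y(M)$ is infinite by (F5), and therefore $C(M)$ is infinite.

*$G_M$ is projective.* Fix a place $\mathfrak p$ of $K$, an embedding $\bar K\subset\bar K_{\mathfrak p}$, and $\theta\in\bar K$. Theorem D gives an $(A_n,A_n)$-cover $f:\mathbb P^1\to\mathbb P^1$ with $n\in I$ and with a pole at $\theta$.

Take $t$ as in (F5) with $|t|_{\mathfrak p}$ large. By continuity of roots, $f^{-1}(t)$ contains a point $\theta'\in M$ as close to $\theta$ as we wish.

If $\mathfrak p$ is real, take $\theta=\sqrt{-1}$. Then $\theta'$ is not real. If $\mathfrak p$ is finite, Krasner's lemma gives $K_{\mathfrak p}(\theta)\subseteq K_{\mathfrak p}(\theta')$. Since every finite extension of $K_{\mathfrak p}$ is generated by an element of $\bar K$, we get $MK_{\mathfrak p}=\bar K_{\mathfrak p}$. Now (F4) applies. ∎

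We also obtain the exact alternating counterpart of the Fried–Völklein presentation.

**Corollary 5.2.** *There is an exact sequence $1\to\hat F_\omega\to G_{\mathbb Q}\to\prod_{n\ge5}A_n\to1$ whose kernel has a PAC fixed field.*

*Proof.* List the geometrically integral affine curves over $\mathbb Q$ as $C_1,C_2,\dots$. By Theorem D and (F5), choose $5\le n_1<n_2<\cdots$ and $A_{n_i}$-extensions $L_{n_i}$ with $C_i(L_{n_i})\ne\emptyset$. For every other $n\ge5$, choose any $A_n$-extension $L_n$. Apply (F1), Lemma 5.1 and (F3) to the compositum of the $L_n$. ∎

*Proof of Corollary E.* Cutting by local parameters at the origin gives a smooth projective curve $X$ with $X(K)\neq\emptyset$ and a nonconstant map $j:X\to A$. Let $n\geq5$ be large enough for Theorem D, and larger than the size of every geometric fibre of $j$. By Northcott's theorem, all torsion points of $A$ of degree at most $n!$ over $K$ are defined over one number field $K'$.

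By (F5), there are infinitely many $A_n$-extensions $L$, each linearly disjoint from $K'$, that are splitting fields of degree $n$ points of $X$. Let $a_1,\dots,a_n\in A(L)$ be the images of the conjugates of such a point. The differences $a_i-a_k$ span a quotient of the standard representation in $A(L)\otimes\mathbb Q$. That representation is irreducible, so it suffices to show that $a_1-a_2$ is not torsion.

If it were, it would lie in $A(L\cap K')=A(K)$. By 2-transitivity, $a_1-a_2=a_1-a_3$. Then $a_2=a_3$, and so all the $a_i$ coincide. This contradicts the choice of $n$. ∎

**What is not proved here.** Shafarevich's conjecture for $\mathbb Q^{\rm ab}$ and the general Fried–Völklein conjecture are not settled by these arguments. Theorem B gives freeness for every infinite $I$, but I do not know whether $\mathbb Q^{{\rm alt},I}$ is PAC when, for example, $I$ is the set of primes.
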